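\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\bbS}{\mathbb S}
\newcommand{\calB}{\mathcal B}
\newcommand{\calI}{\mathcal I}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calV}{\mathcal V}
\newcommand{\wt}{\widetilde}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

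\begin{document}

\title[Spectral determination of the potential]{Landau Hamiltonians beyond the plane: Spectral determination of the potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every bounded, compactly supported potential on $\R^3$ is determined, up to translation and the inversion $x\mapsto -x$, by its scattering phases in constant magnetic fields. No symmetry, smoothness, sign or genericity is assumed, and any family of fields that does not lie on an algebraic cone is sufficient. The conclusion also holds in every dimension $d\ge5$, given an open set of fields. In even dimensions $d\ge6$ we deduce that the eigenvalue clusters of the perturbed Landau Hamiltonian in strong fields determine the potential. The proof continues the spectral data analytically around the Landau levels, and recovers from them the two- and three-point correlations of the Radon transform of the potential.
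\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A constant magnetic field on $\R^d$ is a real skew-symmetric matrix $B$. A charged quantum particle in this field is governed by the Landau Hamiltonian
\begin{equation}
H_0(B)=\Big(\frac1i\nabla-\frac12Bx\Big)^2\qquad\text{on }L^2(\R^d).
\end{equation}
For $d=3$ we identify $B$ with a vector, so that $Bx=B\times x$. We consider the operators
\[
H_V(B)=H_0(B)+V,\qquad V\in\calV,
\]
where $\calV$ is the space of real, bounded, compactly supported measurable functions.

If $B$ is invertible, the spectrum of $H_0(B)$ is a discrete set of infinitely degenerate eigenvalues, the Landau levels, and the potential splits clusters of discrete eigenvalues off them. If $B$ has a kernel, as it always does in $\R^3$, the Landau levels become thresholds of a continuous spectrum. In both cases the displacement of the spectrum is measured by Krein's spectral shift function $\xi_V(E;B)$. This function of the energy $E$ vanishes near $-\infty$ and satisfies
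\begin{equation}\label{krein}
\Tr\big(f(H_V(B))-f(H_0(B))\big)=\int_\R f'(E)\,\xi_V(E;B)\,dE,\qquad f\in C_0^\infty(\R).
\end{equation}
In the gaps it counts eigenvalues, and on the continuous spectrum it is the scattering phase; see \cite[Ch.~8]{Y}.

The distribution of the eigenvalues inside the clusters in the plane was found by Pushnitski, Raikov and Villegas-Blas \cite{PRV} at high energy, and by Hernandez-Duenas, P\'erez-Esteva, Uribe and Villegas-Blas \cite{HPUV} in strong fields. The latter authors asked how much of $V$ can be recovered from the spectrum, regarded as a function of the field, and they gave a first answer.

\begin{theorem}[Hernandez-Duenas, P\'erez-Esteva, Uribe, Villegas-Blas]\label{old}
Let $V,\wt V$ be real Schwartz functions on $\R^2$ such that $H_V(B)$ and $H_{\wt V}(B)$ are isospectral for all sufficiently strong $B$. Then $\norm{V}_{H^s}=\norm{\wt V}_{H^s}$ for every $s$.
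\end{theorem}

There is a limit to what can be recovered. The operator $H_0(B)$ commutes with the magnetic translations and with $x\mapsto-x$. Hence $H_V(B)$ and $H_{\wt V}(B)$ have the same spectral data for all $B$ whenever
\begin{equation}\label{equiv}
\wt V(x)=V(\pm x+a)\quad\text{a.e., for some sign and some }a\in\R^d .
\end{equation}
We call such potentials \emph{equivalent}. We show that in three dimensions this is the only ambiguity.

\begin{theorem}\label{Main}
Let $d=3$, and let $\calB\subset\R^3\setminus\{0\}$ be a set of fields that is not contained in the zero set of a nonzero homogeneous polynomial. Let $V,\wt V\in\calV$, and suppose that for each $B\in\calB$ there is a number $E_0(B)$ with
\[
\xi_V(E;B)=\xi_{\wt V}(E;B)\qquad\text{for a.e. }E>E_0(B).
\]
Then $V$ and $\wt V$ are equivalent.
\end{theorem}

For example, $\calB$ may be a sequence of fields of one fixed strength whose directions are dense in an arbitrarily small cap. Put differently, two inequivalent potentials are distinguished by any \emph{single} field, of any strength, whose direction avoids a certain algebraic curve on the sphere. Some condition on $\calB$ is needed, because fields lying in one plane cannot tell $V$ from its mirror image in that plane.

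The method extends to higher dimensions.

\begin{theorem}\label{High}
Let $d\ge5$ and $V,\wt V\in\calV$. If $\xi_V(\,\cdot\,;B)=\xi_{\wt V}(\,\cdot\,;B)$ for all $B$ in a nonempty open set of skew-symmetric matrices, then $V$ and $\wt V$ are equivalent.
\end{theorem}

In even dimensions this yields a statement about eigenvalues alone, with data of the same kind as in Theorem \ref{old}.

\begin{theorem}\label{Eigen}
Let $d\ge6$ be even and $V,\wt V\in\calV$. Suppose that $H_V(B)$ and $H_{\wt V}(B)$ have the same discrete eigenvalues, with multiplicities, for all invertible $B$ of sufficiently large norm. Then $V$ and $\wt V$ are equivalent. It is enough to assume this for $B$ in a nonempty open set of invertible fields that is stable under $B\mapsto sB$, $s\ge1$.
\end{theorem}

We do not settle the cases $d=2$ and $d=4$. Remark \ref{limits} explains where the argument stops.

The theorems we know of that recover a potential of several variables from a spectrum assume symmetry, analyticity or genericity. See \cite{GU,GW,DHV,Wei} for semiclassical Schr\"odinger operators, \cite{GUW} for the eigenvalue clusters of the harmonic oscillator, and \cite{ER,FHS} for magnetic operators. Without such assumptions the semiclassical spectral invariants can fail to determine the potential \cite{GH,We}. For a constant field in $\R^3$, Arians \cite{A} recovered $V$ from the full scattering operator. Theorem \ref{Main} uses several fields, but only one real number for each field and energy. To our knowledge, no uniqueness theorem from eigenvalues or scattering phases was known for general compactly supported perturbations of a Landau Hamiltonian.

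The invariants in \cite{PRV,HPUV} come from traces $\Tr(P_qV)^\ell$, where $P_q$ projects onto one Landau level. The point of our proof is that, when $B$ has a kernel, the spectrum also determines \emph{mixed} traces. In $\R^3$ these include
\[
\Re\Tr\big(WP_{q_1}WP_{q_2}WP_{q_3}\big),
\]
where $q_1,q_2,q_3$ are independent and $W$ is the integral of $V$ along the field lines. The reason is that each Landau level is a branch point of the spectral data, and the levels can be encircled separately.

Several ingredients have a history. That one determinant, continued around thresholds, gives minors of the scattering matrix goes back to Le Couteur \cite{L} and Newton \cite{N} for finitely many channels; see \cite{KM} for a recent version. Christiansen \cite{C} used two thresholds to recover steplike potentials on the line from their resonances. The continuation of the resolvent around the Landau levels in $\R^3$ is due to Bony, Bruneau and Raikov \cite{BBR}. In our setting each channel has infinite multiplicity, and the minors do not give matrix elements. We extract from them correlation functions averaged over rotations, and undo the averaging by turning the field. The last step adapts the standard recovery of a function from its triple correlation; see \cite{JK}.

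Here is the plan. In \S2 we carry out the continuation around the Landau levels. In \S3 a high energy limit produces the mixed traces, and in \S4 we convert them into correlation functions of $V$. Theorems \ref{Main} and \ref{High} are proved in \S5, and Theorem \ref{Eigen} in \S6. The appendices contain the facts we need on trace ideals and an identity from integral geometry.

\section{The main lemma}

We write $\calL_r$ for the Schatten ideals, $\norm{\cdot}_r$ for their norms, and $\N=\{0,1,\dots\}$. Objects attached to $\wt V$ carry a tilde. Let $\chi$ be the characteristic function of a bounded open set containing the supports of $V$ and $\wt V$. For $z$ outside the spectra put $R_0(z)=(H_0-z)^{-1}$, $R(z)=(H_V-z)^{-1}$, and
\begin{equation}\label{defT}
G(z)=\chi R_0(z)\chi,\qquad T(z)=(1+VG(z))^{-1}V=V-VR(z)V .
\end{equation}
Then $R-R_0=-R_0TR_0$ and $T'=-TG'T$.

Call a holomorphic family $G$ of compact operators \emph{tame} if $G'$ is holomorphic with values in $\calL_{2d}$ and $G^{(2d)}$ is holomorphic with values in $\calL_1$. The family in \eqref{defT} is tame by Lemma \ref{schatten}. For any tame $G$, with $T=(1+VG)^{-1}V$, the derivative $\partial_z^{p-1}(TG')$ is a linear combination of products
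\[
TG^{(j_1)}\cdots TG^{(j_r)},\qquad j_i\ge1,\quad j_1+\dots+j_r=p .
\]
If $p\ge4d^2$, then either $r\ge2d$ or some $j_i\ge2d$, so each product is trace class. We fix $p=12d^2$ and define
\begin{equation}\label{defTheta}
\Theta(z)=\Tr\,\partial_z^{p-1}\big(T(z)G'(z)\big).
\end{equation}
By Lemma \ref{powers} and property (K2) of Appendix A, for the family \eqref{defT} we have
\begin{equation}\label{cauchy}
\Theta(z)=p!\int_\R\frac{\xi_V(E;B)}{(E-z)^{p+1}}\,dE,\qquad \Im z>0 .
\end{equation}

A nonzero field splits $\R^d$ orthogonally as $X\oplus Y$, where $Y=\ker B$ and $X=\Pi_1\oplus\dots\oplus\Pi_n$. Here $\Pi_a$ is a plane on which $B$ is $b_a>0$ times a rotation by a right angle. We use the same symbol $\Pi_a$ for the projection onto this plane.

\begin{definition}
A nonzero field is \emph{admissible} if $m=\dim Y$ is $1$ or $2$ and $b_1,\dots,b_n$ are linearly independent over $\mathbb Q$.
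\end{definition}

Every nonzero field in $\R^3$ is admissible. Fix an admissible $B$. The Landau levels
\[
\Lambda_q=\sum_{a=1}^n(2q_a+1)b_a,\qquad q\in\N^n,
\]
are distinct and form a discrete set, and $H_0=\sum_qP_q\otimes(\Lambda_q-\Delta_Y)$. The projector $P_q$ on $L^2(X)$ has the kernel (see \cite[\S2]{BBR})
\begin{equation}\label{Pq}
P_q(x,x')=e^{-\frac i2\inner{Bx}{x'}}\prod_{a=1}^n\frac{b_a}{2\pi}\,L_{q_a}(t_a)\,e^{-t_a/2},\qquad t_a=\frac{b_a}2|\Pi_a(x-x')|^2,
\end{equation}
where $L_j$ is the $j$-th Laguerre polynomial.

We take $\chi=\chi_X\otimes\chi_Y$, with $\chi_X,\chi_Y$ the characteristic functions of balls. Let $\bbS$ be the unit sphere of $Y$, with counting measure if $m=1$ and arc length if $m=2$. For $k\in\C$ put
\begin{equation}\label{defN}
N(k;y)=\Big(\frac k{2\pi}\Big)^{m-1}\int_\bbS e^{ik\inner\omega y}\,d\omega ,
\end{equation}
and let $N(k)$ be the operator with kernel $\chi_Y(y)N(k;y-y')\chi_Y(y')$. For $\Im z>0$ let $k_q=\sqrt{z-\Lambda_q}$ lie in the first quadrant. For a finite set $S\subset\N^n$ define the trace class operators
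\[
K_q(z)=\frac i{2k_q}\,(\chi_XP_q\chi_X)\otimes N(k_q),\qquad K_S=\sum_{q\in S}K_q,
\]
and the determinant
\[
D_S(z)=\det\big(1-T(z)K_S(z)\big).
\]
These determinants are spectral invariants, up to an elementary factor.

\begin{lemma}\label{MainLemma}
Let $B$ be admissible, and suppose that $\xi_V(E;B)=\xi_{\wt V}(E;B)$ for a.e. $E>E_0$. Let $S$ be a finite set with $\Lambda_q>E_0$ for all $q\in S$. Then there is a polynomial $\pi_S$ such that
\[
\wt D_S(z)=e^{\pi_S(z)}D_S(z),\qquad\Im z>0 .
\]
\end{lemma}

\begin{proof}
Choose a closed path $\gamma$ in $\{\Re z>E_0\}$ that starts in the upper half-plane and avoids the Landau levels, with winding number $1$ about $\Lambda_q$ for $q\in S$ and $0$ about all other levels. We continue $\Theta$ along $\gamma$.

First consider the free resolvent $\rho(\lambda)=(-\Delta_Y-\lambda)^{-1}$, $\lambda=k^2$. Its kernel is
\[
\frac i{2k}\,e^{ik|y-y'|}\quad(m=1),\qquad \frac i4H^{(1)}_0(k|y-y'|)\quad(m=2).
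\]
As a map $L^2_{\rm comp}\to H^2_{\rm loc}$ it is a holomorphic function of $\log\lambda$. One positive turn about $\lambda=0$ replaces $k$ by $e^{i\pi}k$. This subtracts from the kernel $\frac ik\cos k(y-y')$ if $m=1$, and $\frac i2J_0(k|y-y'|)$ if $m=2$, since $H_0^{(1)}(e^{i\pi}w)=H_0^{(1)}(w)-2J_0(w)$. In both cases the subtracted term is
\begin{equation}\label{monodromy}
\frac i{2k}\,N(k;y-y').
\end{equation}
Moreover $(-\Delta_Y-\lambda)\rho'=\rho$, so $\rho'$ is holomorphic as a map $L^2_{\rm comp}\to H^4_{\rm loc}$. On a ball of dimension $m<4$ the inclusion $H^4\subset L^2$ is trace class. Thus $\chi_Y\rho'\chi_Y$ is holomorphic in $\calL_1$ on every sheet.

Now take $\Lambda>\max_\gamma\Re z$, put $Q=\sum_{\Lambda_q>\Lambda}P_q\otimes1$, and write
\[
G(z)=\chi R_0(z)Q\chi+\sum_{\Lambda_q\le\Lambda}(\chi_XP_q\chi_X)\otimes\chi_Y\rho(z-\Lambda_q)\chi_Y .
\]
The bounded operator $(H_0+1)R_0(z)Q$ is holomorphic for $\Re z<\Lambda$, so the first term is tame there by Lemma \ref{schatten}. The sum is finite, and each $\chi_XP_q\chi_X$ is trace class. Therefore $G$ continues along $\gamma$ as a tame family, and by \eqref{monodromy} it returns as $G_S=G-K_S$. By the analytic Fredholm theorem $(1+VG)^{-1}$ continues meromorphically along $\gamma$. So does $\Theta$, and it returns as the function $\Theta_S$ obtained from \eqref{defTheta} by using $G_S$ and $T_S=(1+VG_S)^{-1}V$.

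Put $A=1+VG$ and $M=1-TK_S$. Then $1+VG_S=AM$, so $M$ is invertible off a discrete set. Since $TG'=A^{-1}A'$ and $T_SG_S'=(AM)^{-1}(AM)'$,
\[
T_SG_S'-TG'=M^{-1}\big[A^{-1}A',\,M-1\big]+M^{-1}M' .
\]
Both terms are trace class. The first has trace zero, because $M-1$ is trace class and commutes with $M^{-1}$. The second has trace $D_S'/D_S$. Hence
\begin{equation}\label{jump}
\Theta_S-\Theta=\partial_z^{p-1}\big(D_S'/D_S\big).
\end{equation}

By \eqref{cauchy} and the hypothesis, $\Theta-\wt\Theta$ extends holomorphically to the whole half-plane $\Re z>E_0$. It is therefore unchanged by continuation along $\gamma$, that is, $\Theta_S-\wt\Theta_S=\Theta-\wt\Theta$. By \eqref{jump}, the logarithmic derivative of $\wt D_S/D_S$ is a polynomial.
\end{proof}

\section{Reduction to products of Landau projectors}

We keep $B$ admissible and let $z$ tend to infinity along the curve
\begin{equation}\label{curve}
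z=k^2+i\sqrt k,\qquad k\to+\infty .
\end{equation}
On this curve, by \eqref{defT} and for each fixed $q$,
\begin{equation}\label{born}
\norm{T(z)-V}=O(k^{-1/2}),\qquad k_q=k+O(k^{-1/2}).
\end{equation}
We put $\nu_k=(k/2\pi)^{m-1}$. From now on $\ell$ is $2$ or $3$, and indices in cyclic products are taken modulo $\ell$.

\subsection{The free directions}

\begin{lemma}\label{Nbounds}
For $k\ge1$ we have $N(k)\ge0$, $\norm{N(k)}\le C$ and $\norm{N(k)}_1\le C\nu_k$. For $\epsilon\in\C$ with $|\epsilon|\le1$,
\[
\norm{N(k+\epsilon)-N(k)}\le C|\epsilon|,\qquad \norm{N(k+\epsilon)-N(k)}_1\le C|\epsilon|\,\nu_k .
\]
\end{lemma}

\begin{proof}
For $\kappa\in\C$ define $\Gamma(\kappa):L^2(\bbS)\to L^2(Y)$ by
\[
\Gamma(\kappa)g(y)=\chi_Y(y)\int_\bbS e^{i\kappa\inner\omega y}g(\omega)\,d\omega .
\]
Then $N(\kappa)=(\kappa/2\pi)^{m-1}\Gamma(\kappa)\Gamma(\bar\kappa)^*$. Clearly $\norm{\Gamma(k)}_2\le C$. We also have $\norm{\Gamma(k)}^2\le Ck^{1-m}$. This is trivial for $m=1$. For $m=2$ take $\phi\in C_0^\infty(Y)$ with $\phi\ge\chi_Y$, and apply Schur's test to
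\[
\norm{\Gamma(k)g}^2\le\iint\widehat\phi\big(k(\omega'-\omega)\big)\,g(\omega)\overline{g(\omega')}\,d\omega\,d\omega' .
\]
Finally,
\[
\Gamma(k+\epsilon)-\Gamma(k)=\sum_{\alpha\ne0}\frac{(i\epsilon)^{|\alpha|}}{\alpha!}\,y^\alpha\,\Gamma(k)\,\omega^\alpha
\]
obeys the same two bounds as $\Gamma(k)$, with an extra factor $C|\epsilon|$. The lemma follows.
\end{proof}

\begin{lemma}\label{lines}
Let $\Phi\in C_0^\infty(Y^{\ell-1})$, and put $v_\ell=0$. Then
\[
\lim_{k\to\infty}\frac1{\nu_k}\int\Phi(v)\prod_{j=1}^\ell N(k;v_j-v_{j+1})\,dv=\int_\bbS\int_{\R^{\ell-1}}\Phi(\tau_1\omega,\dots,\tau_{\ell-1}\omega)\,d\tau\,d\omega .
\]
\end{lemma}

\begin{proof}
Let $\Psi(\zeta)=\int\Phi(v)e^{i\inner v\zeta}dv$. By \eqref{defN}, the expression under the limit is
\[
\nu_k^{\ell-1}\int_{\bbS^\ell}\Psi\big(k(\omega_1-\omega_0),\dots,k(\omega_{\ell-1}-\omega_{\ell-2})\big)\,d\omega_0\cdots d\omega_{\ell-1}.
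\]
If $m=1$, the two terms in which all $\omega_j$ agree give $2\int\Phi$, and the others tend to zero. This is the claim.

If $m=2$, let $\theta_j/k\in(-\pi,\pi]$ be the angle from $\omega_{j-1}$ to $\omega_j$. For fixed $\omega_0$ and $\theta$, the vector $k(\omega_j-\omega_{j-1})$ tends to $\theta_j\omega_0^\perp$, and its length is at least $2|\theta_j|/\pi$. By dominated convergence the limit is
\[
(2\pi)^{1-\ell}\int_\bbS\int_{\R^{\ell-1}}\Psi(\theta_1\omega^\perp,\dots,\theta_{\ell-1}\omega^\perp)\,d\theta\,d\omega .
\]
Fourier inversion in $\theta$ gives the claim.
\end{proof}

\subsection{The mixed traces}

The $\ell$-point correlation of $V$ is the continuous, compactly supported function
\[
C_\ell(w_1,\dots,w_{\ell-1})=\int_{\R^d}V(x)\,V(x+w_1)\cdots V(x+w_{\ell-1})\,dx .
\]
Its reduction to $X^{\ell-1}$ is
\begin{equation}\label{reduced}
c_\ell(u)=\int_\bbS\int_{\R^{\ell-1}}C_\ell(u_1+\tau_1\omega,\dots,u_{\ell-1}+\tau_{\ell-1}\omega)\,d\tau\,d\omega .
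\end{equation}
For $q^1,\dots,q^\ell\in\N^n$ we put, with $u_\ell=0$,
\begin{equation}\label{defI}
\calI(q^1,\dots,q^\ell)=\int_{X^{\ell-1}}c_\ell(u)\prod_{j=1}^\ell P_{q^j}(u_j,u_{j+1})\,du .
\end{equation}
When $m=1$ this equals $2\Tr(WP_{q^1}\cdots WP_{q^\ell})$, where $W=\int_YV\,dy$.

\begin{proposition}\label{limit}
Along the curve \eqref{curve},
\[
\Tr\big(TK_{q^1}\cdots TK_{q^\ell}\big)=\nu_k\Big(\frac i{2k}\Big)^\ell\big(\calI(q^1,\dots,q^\ell)+o(1)\big).
\]
The number $\calI$ is unchanged by cyclic permutations of its arguments, and is conjugated when their order is reversed.
\end{proposition}

\begin{proof}
Let $A_q=(\chi_XP_q\chi_X)\otimes N(k)\ge0$. By \eqref{born} and Lemma \ref{Nbounds}, the operator $\frac{2k}iTK_q-VA_q$ has norm $O(k^{-1/2})$ and trace norm $O(\nu_kk^{-1/2})$. It thus suffices to prove
\begin{equation}\label{limitA}
\nu_k^{-1}\Tr\big(VA_{q^1}\cdots VA_{q^\ell}\big)\longrightarrow\calI(q^1,\dots,q^\ell).
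\end{equation}
The symmetries of $\calI$ follow as well, since $V$ and $A_q$ are self-adjoint.

By \eqref{Pq}, the cyclic product $\prod_jP_{q^j}(x_j,x_{j+1})$ is invariant under a common translation of the $x_j$. Hence the trace in \eqref{limitA} is the integral in Lemma \ref{lines}, with
\[
\Phi(v)=\int_{X^{\ell-1}}C_\ell(u+v)\prod_jP_{q^j}(u_j,u_{j+1})\,du .
\]
This proves \eqref{limitA} for smooth $V$.

The kernel of $A_q$ is $O(\nu_k)$ on the diagonal. So for any bounded real function $U$,
\[
\norm{UA_q}_2^2\le\norm{A_q}\,\Tr(UA_qU)\le C\nu_k\norm U_{L^2}^2 .
\]
Estimate two factors in $\calL_2$ and any remaining factor in norm. We see that, on sets of potentials with $|V|\le C\chi$, the left side of \eqref{limitA} is Lipschitz for the $L^2$ norm, uniformly in $k$. The right side is also continuous for that norm. The general case follows by mollifying $V$.
\end{proof}

\begin{corollary}\label{invariant}
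Under the hypotheses of Lemma \ref{MainLemma}, if $q^1,\dots,q^\ell$ are distinct and all $\Lambda_{q^j}>E_0$, then
\[
\Re\calI(q^1,\dots,q^\ell)=\Re\wt\calI(q^1,\dots,q^\ell).
\]
\end{corollary}

\begin{proof}
Let $S=\{q^1,\dots,q^\ell\}$. Along \eqref{curve} we have $\norm{TK_q}=O(k^{-1})$ and $\norm{TK_q}_1=O(\nu_kk^{-1})$. For large $k$ and $S'\subset S$ we may therefore define
\[
\log D_{S'}=-\sum_{r\ge1}\frac1r\Tr(TK_{S'})^r,\qquad \Sigma(k)=\sum_{S'\subset S}(-1)^{|S\setminus S'|}\log D_{S'} .
\]
Expand the powers into words in the operators $TK_q$. By inclusion and exclusion, the words that survive in $\Sigma$ are those containing every $q\in S$. The words of length greater than $\ell$ contribute $O(\nu_kk^{-\ell-1})$. Those of length $\ell$ are the $\ell!$ orderings of $S$. By Proposition \ref{limit},
\begin{equation}\label{Sigma}
\Sigma(k)=-(\ell-1)!\,\nu_k\Big(\frac i{2k}\Big)^\ell\big(\Re\calI(q^1,\dots,q^\ell)+o(1)\big).
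\end{equation}
In particular $\Sigma(k)\to0$, because $\ell>m-1$.

By Lemma \ref{MainLemma}, $\wt\Sigma-\Sigma$ agrees with a polynomial in $z$ modulo $2\pi i\mathbb Z$. Being continuous in $k$, it is itself a polynomial in $z$. It tends to zero, so it vanishes. Now compare the leading terms in \eqref{Sigma}.
\end{proof}

\section{Analysis of the mixed traces}

For $u\in X^{\ell-1}$ let $g_a(u)$ be the Gram matrix of $\Pi_au_1,\dots,\Pi_au_{\ell-1}$. We now show that the spectrum determines the integral of $c_\ell$ against every function of these matrices.

\subsection{Removing the Laguerre polynomials}

Put $\varphi(u)=0$ if $\ell=2$, and $\varphi(u)=\frac12\inner{Bu_1}{u_2}$ if $\ell=3$.

\begin{lemma}\label{laguerre}
Let $B$ be admissible, and suppose that $\xi_V(E;B)=\xi_{\wt V}(E;B)$ for a.e. large $E$. Then for every locally bounded Borel function $F$,
\begin{equation}\label{withphase}
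\int_{X^{\ell-1}}(c_\ell-\wt c_\ell)\,F(g_1,\dots,g_n)\cos\varphi\;du=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $t_{ja}=\frac{b_a}2|\Pi_a(u_j-u_{j+1})|^2$, with $u_\ell=0$. Since $\ell\le3$, the matrices $g_a$ are linear functions of $t=(t_{ja})\in\R^{\ell n}$. Let $\sigma$ be the push-forward of $(c_\ell-\wt c_\ell)\cos\varphi\,du$ under $u\mapsto t$. This is a signed measure of compact support, and we must show that it is zero. By \eqref{Pq} and \eqref{defI}, $\Re(\calI-\wt\calI)$ is a positive constant times
\[
h(q^1,\dots,q^\ell)=\int\prod_{j,a}L_{q^j_a}(t_{ja})\,e^{-t_{ja}/2}\,d\sigma(t).
\]

The formula $L_\zeta(t)=\sum_{r\ge0}\binom\zeta r\frac{(-t)^r}{r!}$ extends the Laguerre polynomials to an entire function of the index $\zeta$. From $\big|\binom\zeta r\big|\le2^r(|\zeta|^r+r^r)/r!$ we get
\[
|L_\zeta(t)|\le e^{2\sqrt{2|\zeta|t}}+e^{2et},\qquad t\ge0 .
\]
Thus $h$ extends to an entire function on $\C^{\ell n}$, of order at most $1/2$.

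By Corollary \ref{invariant}, there is an integer $r_0$ such that $h$ vanishes at every point of $\N^{\ell n}$ where $q^1_1,\dots,q^\ell_1$ are distinct and larger than $r_0$. Hence the product of $h$ with
\[
\prod_{i<j}(q^i_1-q^j_1)\;\prod_j\prod_{r=0}^{r_0}(q^j_1-r)
\]
vanishes on all of $\N^{\ell n}$. By Jensen's formula, an entire function of one variable of order less than $1$ that vanishes on $\N$ is zero. Applying this to one variable at a time gives $h\equiv0$. The Laguerre polynomials span all polynomials, so $\sigma=0$.
\end{proof}

\subsection{Removing the magnetic phase}

\begin{lemma}\label{analytic}
If $\xi_V(\,\cdot\,;B)=\xi_{\wt V}(\,\cdot\,;B)$ for all $B$ in a nonempty open set, then this holds for all $B$.
\end{lemma}

\begin{proof}
Fix $t>0$. The trace class operator $e^{-tH_V}-e^{-tH_0}$ has a continuous kernel, given by the Feynman--Kac--It\^o formula \cite{BHL}. Integrating it over the diagonal and using (K2), we obtain
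\begin{multline*}
-t\int e^{-tE}\xi_V(E;B)\,dE\\
=(4\pi t)^{-d/2}\;\mathbb E\Big[e^{-\frac i2\int_0^t\inner{B\beta}{d\beta}}\int_{\R^d}\big(e^{-\int_0^tV(x+\beta_s)\,ds}-1\big)\,dx\Big].
\end{multline*}
Here $\beta$ is Brownian motion with generator $\Delta$, conditioned on $\beta_0=\beta_t=0$. The inner integral does not depend on $B$, and is bounded by $t\norm V_{L^1}e^{t\norm V_\infty}$. The phase is a linear form in $B$ whose coefficients are the L\'evy areas of $\beta$ in the coordinate planes. Each of these has characteristic function $tb/\sinh tb$, and so has a finite exponential moment. The right side is therefore real analytic in $B$. It follows that $\xi_V$ and $\xi_{\wt V}$ have the same Laplace transform for every $B$.
\end{proof}

\begin{proposition}\label{gram}
Assume either the hypotheses of Theorem \ref{Main}, with $B\in\calB$, or those of Theorem \ref{High}, with $B$ any admissible field. Then for $\ell=2,3$ and every locally bounded Borel function $F$,
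\begin{equation}\label{nophase}
\int_{X^{\ell-1}}(c_\ell-\wt c_\ell)\,F(g_1,\dots,g_n)\,du=0 .
\end{equation}
\end{proposition}

\begin{proof}
In the second case, Lemma \ref{analytic} allows us to apply \eqref{withphase} to the fields $sB$, $s>0$. This replaces $\varphi$ by $s\varphi$ and changes nothing else. Let $s\to0$.

In the first case only $\ell=3$ needs an argument. Here $n=1$, and $\cos\varphi=\cos\big(\frac{b_1}2\sqrt{\det g_1}\big)$ is a function of $g_1$ that is nonzero for a.e. $u$. Apply \eqref{withphase} to the function equal to $F/\cos\varphi$ where $|\cos\varphi|>\delta$ and to zero elsewhere, and let $\delta\to0$.
\end{proof}

\section{Proof of Theorems \ref{Main} and \ref{High}}

For $s\in\R^{\ell-1}$ and a tuple $w$ of $\ell-1$ vectors, write $w[s]=\sum_js_jw_j$. For $\eta\in\R^d$ put
\[
\beta_\ell(\eta,s)=\int C_\ell(w)\,e^{-i\inner\eta{w[s]}}\,dw=\widehat V\Big(-\sum_js_j\eta\Big)\prod_j\widehat V(s_j\eta).
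\]
For a unit vector $\eta$, this is the Fourier transform of the $\ell$-point correlation of the Radon transform of $V$ over the hyperplanes normal to $\eta$.

\begin{proposition}\label{rays}
Under the hypotheses of Theorem \ref{Main} or of Theorem \ref{High}, $\Re\beta_\ell=\Re\wt\beta_\ell$ for $\ell=2,3$.
\end{proposition}

We use Funk's theorem in the following form \cite[Ch.~III, \S1]{H}. Let $1\le j\le e-2$. A continuous even function on the unit sphere of $\R^e$ whose mean over every great $j$-sphere vanishes is zero.

\begin{proof}
Fix $\ell$, $s$ and an integer $r\ge0$. Expanding the cosine, we see that it is enough to prove that the even homogeneous polynomial
\[
\calM(\eta)=\int(C_\ell-\wt C_\ell)(w)\,\inner\eta{w[s]}^{2r}\,dw
\]
vanishes on the unit sphere.

\emph{Odd dimensions.} Here $m=1$ and $Y=\R\omega$, with $|\omega|=1$. The function $|u[s]|^{2r}$ on $X^{\ell-1}$ depends only on $g_1+\dots+g_n$. By \eqref{nophase} and \eqref{reduced},
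\begin{equation}\label{cone}
\int(C_\ell-\wt C_\ell)(w)\,\big(|\omega|^2\,|w[s]|^2-\inner\omega{w[s]}^2\big)^r\,dw=0 .
\end{equation}
The left side is a homogeneous polynomial in $\omega$. If $d=3$ it vanishes on $\calB$, and hence identically. If $d\ge5$ it vanishes identically because every line is the kernel of an admissible field. For $|\omega|=1$, the left side of \eqref{cone} is a positive constant times the mean of $\calM$ over the unit sphere of $\omega^\perp$. By Funk's theorem, $\calM=0$.

\emph{Even dimensions $d\ge6$.} Here $m=2$. Fix a plane $Y$ and let $X=Y^\perp$, so that $\dim X\ge4$. Let $g(u)$ be the Gram matrix of $u\in X^{\ell-1}$. For a unit vector $\eta\in X$, the parallelepiped spanned by the projections of the $u_j$ onto $X\cap\eta^\perp$ has $(\ell-1)$-dimensional volume
\[
v_\eta(u)=\det\Big(g(u)-\big(\inner\eta{u_i}\inner\eta{u_j}\big)_{i,j}\Big)^{1/2}.
\]
Define a continuous even function on the unit sphere of $X$ by
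\[
f_Y(\eta)=\int_{X^{\ell-1}}(c_\ell-\wt c_\ell)(u)\,v_\eta(u)\,\inner\eta{u[s]}^{2r}\,du .
\]
Every plane in $X$ is the plane $\Pi_1$ of some admissible field with kernel $Y$. Average $v_\eta(u)\inner\eta{u[s]}^{2r}$ over the unit circle of $\Pi_1$. The result depends only on $g$ and on $\Pi_1u$, and is invariant under the orthogonal group of $\Pi_1$. It is therefore a function of $g=g_1+\dots+g_n$ and $g_1$. By \eqref{nophase}, $f_Y$ has mean zero on every great circle, so $f_Y=0$.

Now fix a unit vector $\eta\in\R^d$, and let $Y$ range over the planes in $Z=\eta^\perp$. Define $\psi\in C_c(Z^{\ell-1})$ by
\[
\psi(w)=\int_{\R^{\ell-1}}(C_\ell-\wt C_\ell)(w_1+a_1\eta,\dots,w_{\ell-1}+a_{\ell-1}\eta)\,\inner sa^{2r}\,da .
\]
Then $\int\psi=\calM(\eta)$. By \eqref{reduced}, $f_Y(\eta)$ is the integral $\lambda_Y(\psi)$ of Appendix B. Lemma \ref{BP} shows that the average of $f_Y(\eta)$ over $Y$ is a positive multiple of $\calM(\eta)$. Hence $\calM(\eta)=0$.
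\end{proof}

Both theorems now follow from the next statement.

\begin{proposition}
If $V,\wt V\in\calV$ and $\Re\beta_\ell=\Re\wt\beta_\ell$ for $\ell=2,3$, then $V$ and $\wt V$ are equivalent.
\end{proposition}

\begin{proof}
Let $F$ and $\wt F$ be the Fourier transforms of $V$ and $\wt V$. They are entire functions. The case $\ell=2$ says that $|F|=|\wt F|$ on $\R^d$, and we may assume $F\not\equiv0$. The numbers $\beta_3$ and $\wt\beta_3$ then have the same modulus and the same real part, so
\[
\big(\wt\beta_3-\beta_3\big)\big(\wt\beta_3-\overline{\beta_3}\big)=0\qquad\text{on }\R^d\times\R^2 .
\]
Both factors are real analytic, so one of them vanishes identically. Replacing $V(x)$ by $V(-x)$ conjugates $\beta_3$. We may therefore assume that $\wt\beta_3=\beta_3$.

Let $F_j$ and $\wt F_j$ be the homogeneous terms of degree $j$ in the Taylor series at $0$, and let $F_r$ be the first nonzero term of $F$. Take $\eta\in\R^d$ with $F_r(\eta)\ne0$. The meromorphic function $\phi(s)=\wt F(s\eta)/F(s\eta)$ has modulus one on $\R$, so it has no real poles, and $\phi(-s)=\overline{\phi(s)}$ there. The identity $\wt\beta_3=\beta_3$ gives
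\[
\phi(s_1)\,\phi(s_2)=\phi(s_1+s_2)
\]
on a dense subset of $\R^2$, and hence everywhere. Thus $\phi(s)=e^{is\,a(\eta)}$ with $a(\eta)$ real. Comparing the coefficients of $s^{r+1}$ in $\wt F(s\eta)=e^{is\,a(\eta)}F(s\eta)$, we find
\[
a=\frac{\wt F_{r+1}-F_{r+1}}{iF_r}.
\]
So $a$ is a rational function, homogeneous of degree one. By analytic continuation, $\wt F=e^{ia}F$ on the connected set $\{F_r\ne0\}\subset\C^d$.

Suppose that $a$ is not a polynomial, and write it in lowest terms. By the Nullstellensatz there is a point where the denominator vanishes and the numerator does not. Join it by a complex line to a point where $FF_r\ne0$. On this line $a$ has a pole, so $e^{ia}$ has an essential singularity. This is impossible, since $\wt F/F$ is meromorphic on the line. Therefore $a$ is a real linear form, and $\wt V$ is a translate of $V$.
\end{proof}

\section{An inverse result for eigenvalue clusters}

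Theorem \ref{Eigen} is a consequence of Theorem \ref{High} and the following lemma.

\begin{lemma}
Let $B$ be invertible. If $H_V(sB)$ and $H_{\wt V}(sB)$ have the same discrete eigenvalues, with multiplicities, for all $s\ge1$, then $\xi_V(\,\cdot\,;B)=\xi_{\wt V}(\,\cdot\,;B)$ a.e.
\end{lemma}

\begin{proof}
A dilation transforms $s^{-1}H_V(sB)$ into $H_{V_s}(B)$, where
\[
V_s(x)=s^{-1}V(s^{-1/2}x).
\]
So we can keep the field fixed, and we drop it from the notation. The spectrum of $H_0$ is a discrete set. Let $J$ be a component of its complement. The potentials are relatively compact, so $H_{V_s}$ and $H_{\wt V_s}$ have discrete spectrum in $J$. By (K3) and the hypothesis, $\xi_{V_s}-\xi_{\wt V_s}$ equals an integer $\iota(s)$ a.e. on $J$. We must show that $\iota(1)=0$. This is clear if $J$ is the unbounded component, so let $J$ be bounded.

The map $s\mapsto V_s$ is continuous in $L^2$. By Lemma \ref{powers} and (K1), $\xi_{V_s}$ depends continuously on $s$ in $L^1(J)$, and so does $\xi_{\wt V_s}$. Hence $\iota$ is constant.

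Take $s$ so large that $\norm{V_s}_\infty$ and $\norm{\wt V_s}_\infty$ are less than $|J|/3$. For $0\le\tau\le1$, the middle third of $J$ contains no spectrum of $H_{\tau V_s}$. There $\xi_{\tau V_s}$ equals an integer, which depends continuously on $\tau$ and vanishes at $\tau=0$. So $\xi_{V_s}=0$ on the middle third. The same holds for $\wt V_s$, and thus $\iota=0$.
\end{proof}

\begin{remark}\label{limits}
In the plane a nonzero field has no kernel. The Landau levels are then not branch points, and Lemma \ref{MainLemma} has no counterpart. For $d=4$ the arguments of \S\S2--4 apply, but $X$ is a single plane, so we cannot turn $\Pi_1$ inside $X$ as in the proof of Proposition \ref{rays}. Our method also leaves open whether one field in $\R^3$ determines every $V\in\calV$ up to the isometries that preserve the direction of the field lines.
\end{remark}

\appendix

\section{Trace ideals and the spectral shift function}

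In this appendix $B$ is arbitrary.

\begin{lemma}\label{schatten}
We have $\chi(H_0+1)^{-1}\in\calL_{2d}$ and $\chi(H_0+1)^{-2d}\in\calL_1$.
\end{lemma}

\begin{proof}
By the diamagnetic inequality \cite{AHS}, the kernel of $(H_0+1)^{-j}$ is bounded in absolute value by that of $(1-\Delta)^{-j}$. An operator $f(x)g(-i\nabla)$ with $f,g\in L^{2d}$ lies in $\calL_{2d}$, and domination of kernels preserves Schatten classes of even integer order \cite[Theorems 4.1 and 2.13]{S}. This gives the first claim. For the second, write
\[
\chi(H_0+1)^{-2d}=\big[\chi(H_0+1)^{-d}\langle x\rangle^d\big]\,\big[\langle x\rangle^{-d}(H_0+1)^{-d}\big].
\]
The convolution kernel of $(1-\Delta)^{-d}$ is bounded and decays exponentially, so both factors are Hilbert--Schmidt.
\end{proof}

\begin{lemma}\label{powers}
Let $p\ge4d^2$, and let $z$ be outside the spectra of $H_0$ and $H_V$. Then $R^p-R_0^p\in\calL_1$ and
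\[
(p-1)!\,\Tr(R^p-R_0^p)=-\Tr\,\partial_z^{p-1}(TG').
\]
If $V_j\to V$ in $L^2$ and $|V_j|\le(\mu-1)\chi$, then
\[
\norm{(H_{V_j}+\mu)^{-p}-(H_V+\mu)^{-p}}_1\to0 .
\]
\end{lemma}

\begin{proof}
We have $(p-1)!\,(R^p-R_0^p)=-\partial_z^{p-1}\big(R_0\chi\cdot T\chi R_0\big)$. This is a linear combination of products
\[
(R_0^{a}\chi)\,(TG^{(j_1)})\cdots(TG^{(j_r)})\,(T\chi R_0^{a'}),\qquad a+a'+j_1+\dots+j_r=p+1,
\]
in which $r\ge0$ and all exponents are positive. Either there are at least $2d$ factors, or one exponent is at least $2d$. By Lemma \ref{schatten} each product is trace class, and its trace is unchanged when the first factor is moved to the end. Since $T\chi R_0\cdot R_0\chi=TG'$, the formula follows from Leibniz's rule.

For the last claim take $z=-\mu$. By \eqref{defT}, the operators $T$ attached to the $V_j$ are uniformly bounded and converge strongly. Each factor in parentheses therefore converges in the Schatten norm used to estimate it.
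\end{proof}

Let $p_0=4d^2$ and $\mu>\norm V_\infty$. The function $\xi_V$ is obtained by applying Krein's theorem to the pair $(H_V+\mu)^{-p_0}$, $(H_0+\mu)^{-p_0}$ and changing variables. It has the following standard properties \cite[Ch.~8]{Y}.

\begin{enumerate}
\item[(K1)] If $U,V\in\calV$ and $\mu>\norm U_\infty,\norm V_\infty$, then
\[
p_0\int_{-\mu}^\infty\frac{|\xi_V-\xi_U|}{(E+\mu)^{p_0+1}}\,dE\le\norm{(H_V+\mu)^{-p_0}-(H_U+\mu)^{-p_0}}_1 .
\]
\item[(K2)] Formula \eqref{krein} holds for $f(E)=e^{-tE}$ with $t>0$, and for $f(E)=(E-z)^{-3p_0}$ with $z\notin\R$. Indeed, these are $C^2$ functions of $(E+\mu)^{-p_0}$ up to the value $0$.
\item[(K3)] On an open interval that contains no spectrum of $H_0$, $\xi_V$ is an integer-valued step function. It decreases at each eigenvalue of $H_V$ by the multiplicity, and is locally constant elsewhere.
\end{enumerate}

\section{An identity from integral geometry}

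The following is a formula of Blaschke--Petkantschin type. Let $Z$ be a Euclidean space of dimension $e\ge j+2$. For $u\in Z^j$ let $\vol(u)$ be the square root of the Gram determinant. For a plane $Y\subset Z$ with unit circle $\bbS$, and for $\psi\in C_c(Z^j)$, put
\[
\lambda_Y(\psi)=\int_\bbS\int_{(Z\cap Y^\perp)^j}\int_{\R^j}\psi(u_1+\tau_1\omega,\dots,u_j+\tau_j\omega)\,\vol(u)\,d\tau\,du\,d\omega .
\]
In \S5 we use this with $e=d-1$ and $j=\ell-1$.

\begin{lemma}\label{BP}
There is a constant $c>0$ such that
\[
\int\lambda_Y(\psi)\,dY=c\int_{Z^j}\psi(w)\,dw,
\]
where $dY$ is the invariant probability measure on the planes in $Z$.
\end{lemma}

\begin{proof}
The left side defines a positive Radon measure $\lambda$ on $Z^j$, invariant under $O(Z)$. It is nonzero because $e-2\ge j$. It is carried by the open set $\mathcal O$ of linearly independent tuples, since the vectors $u_i+\tau_i\omega$ are independent whenever $\vol(u)\ne0$.

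Let $A\in GL_j(\R)$ act on tuples by linear combinations, and replace $\psi(w)$ by $\psi(wA)$. In the resulting change of variables, $du$, $d\tau$ and $\vol(u)$ contribute the factors $|\det A|^{-(e-2)}$, $|\det A|^{-1}$ and $|\det A|^{-1}$. Their product is $|\det A|^{-e}$, as for Lebesgue measure. Hence $\vol(w)^{-e}\,d\lambda$ and $\vol(w)^{-e}\,dw$ are both invariant under $O(Z)\times GL_j(\R)$. This group acts transitively on $\mathcal O$, and invariant Radon measures on a homogeneous space are proportional.
\end{proof}

\end{document}
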